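\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ques}[theorem]{Question}
\newtheorem{innerrestate}{}
\newenvironment{restate}[1]{\renewcommand\theinnerrestate{#1}\innerrestate}{\endinnerrestate}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cp}{\operatorname{Cap}}
\newcommand{\md}{\operatorname{Mod}}
\newcommand{\sep}{\operatorname{sep}}

\title{A criterion for coarse embeddings into hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

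\begin{abstract}
We prove that a finitely generated group coarsely embeds into some hyperbolic group if and only if it admits a Lipschitz injection into some hyperbolic group, and that this happens exactly when its $L^p$-Poincar\'e profile is $O(r^{1-1/p})$ for some $p$. There are corresponding criteria for graphs of bounded degree. As applications, minor-free graphs of bounded degree admit Lipschitz injections into hyperbolic groups, and every group or bounded degree graph with separation profile $O(r^{1-\epsilon})$ has finite asymptotic dimension.
\end{abstract}

\maketitle

\section{Introduction}

There are two common ways to say that one space sits inside another with arbitrary distortion. One asks that distant points stay distant, and the other only that the map be injective. All our spaces are connected graphs of bounded degree, identified with their vertex sets, and a finitely generated group is identified with a Cayley graph.

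\begin{definition}
Let $f$ be a Lipschitz map from a graph $X$ to a metric space. It is a \emph{coarse embedding} if $d(f(x),f(y))\to\infty$ uniformly as $d(x,y)\to\infty$. It is \emph{regular} if the preimages of unit balls have uniformly bounded cardinality. If the target is a graph and $f$ is injective, then $f$ is a \emph{Lipschitz embedding}.
\end{definition}

Coarse embeddings and Lipschitz embeddings are both regular, and both generalize the inclusion of a subgroup. A hyperbolic group can contain much more in these senses than it contains algebraically. For example, every $\Z^n$ coarsely embeds into a hyperbolic group, along a horosphere.

In dimension two this does not happen. Extending a theorem of Gersten \cite{gersten}, Kropholler and Pengitore \cite{KP} showed that a finitely presented group which coarsely embeds into a hyperbolic group of geometric dimension $2$ is hyperbolic. They also asked to what extent Lipschitz embeddings behave like coarse embeddings. With no restriction on dimension, the problem of deciding which groups embed into hyperbolic groups has mostly been studied through obstructions: the separation profile of Benjamini, Schramm and Tim\'ar \cite{BST}, the fat bigons of Hume and Sisto \cite{HS}, and the Poincar\'e profiles of Hume, Mackay and Tessera \cite{HMT1,HMT2}.

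We need the following notation. For a function $f$ on a finite graph $\Gamma$, let $\bar f$ be its mean and let $\|\nabla f\|_p$ be the $\ell^p$-norm of its differences across the edges. For $1\le p<\infty$, the \emph{$L^p$-Poincar\'e profile} of $X$ is
\[
\Lambda^p_X(r)=\sup_{\Gamma\subset X,\ 2\le|\Gamma|\le r}\ \inf_{f\text{ nonconstant}}\ |\Gamma|\,\frac{\|\nabla f\|_p}{\|f-\bar f\|_p}.
\]
The \emph{separation profile} $\sep_X(r)$ is the least $k$ such that every subgraph $\Gamma$ with at most $r$ vertices can be cut into components of size at most $|\Gamma|/2$ by deleting at most $k$ vertices. The known obstruction is as follows.

\begin{theorem}[{\cite{HMT1}}]\label{thm:HMT}
If $X$ admits a regular map to a hyperbolic group, then $\Lambda^p_X(r)=O(r^{1-1/p})$ for all sufficiently large $p$.
\end{theorem}

Our main theorem says that, for groups, there is no other obstruction.

\begin{restate}{Theorem \ref{thm:groups}}
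For a finitely generated group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ coarsely embeds into a hyperbolic group.
\item $G$ admits a Lipschitz embedding into a hyperbolic group.
\item $\Lambda^p_G(r)=O(r^{1-1/p})$ for some $p<\infty$.
\end{enumerate}
\end{restate}

In particular, any obstruction to coarsely embedding a group into hyperbolic groups also rules out Lipschitz embeddings. Applied to the results of \cite{HS}, this gives the following.

\begin{corollary}
A finitely generated group with exponentially many fat bigons, such as a group with exponential growth and linear divergence, admits no regular map to a hyperbolic group.
\end{corollary}

Theorem \ref{thm:groups} is deduced from a statement about arbitrary graphs. A \emph{weight} on a graph is a function $\omega$ from its vertices to $[0,\infty)$. The \emph{$\omega$-length} of a path is the sum of $\omega$ over its vertices, ends included. An \emph{$(\omega,R)$-cluster} is a set of vertices any two of which, equal or not, are joined by a path of $\omega$-length at most $R$. We say that $\omega$ \emph{halves} a finite set $S$ if no $(\omega,1)$-cluster contains more than half of $S$. Put
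\begin{align*}
\cp^p_X(N)&=\sup_{\Gamma,\,S}\ \inf\{\|\omega\|_p^p : \omega\text{ is a weight on $\Gamma$ which halves }S\},\\
\md_p(x,y)&=\inf\{\|\omega\|_p^p : \text{every path in $X$ from $x$ to $y$ has $\omega$-length}\ge1\},
\end{align*}
where $\Gamma$ runs over the finite subgraphs of $X$ and $S$ over the subsets of $\Gamma$ with at most $N$ points. One always has $\cp^p_X(N)\le 2^pN$.

\begin{restate}{Theorem \ref{thm:graphs}}
For a graph $X$, the following are equivalent.
\begin{enumerate}
\item $X$ admits a Lipschitz embedding into a hyperbolic group.
\item $\cp^p_X$ is bounded for some $p$.
\item $\cp^p_X(N)=O(N^{1-\epsilon})$ for some $p$ and some $\epsilon>0$.
\end{enumerate}
Moreover, $X$ coarsely embeds into a hyperbolic group if and only if, for some $p$, the function $\cp^p_X$ is bounded and $\md_p(x,y)\to0$ uniformly as $d(x,y)\to\infty$.
\end{restate}

Circle packing produces regular maps from planar triangulations of bounded degree to $\HH^3$. Theorem \ref{thm:graphs} gives a substitute for graphs with any excluded minor.

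\begin{restate}{Corollary \ref{cor:minor}}
A graph of bounded degree with no $K_t$ minor admits a Lipschitz embedding into a hyperbolic group.
\end{restate}

The same method describes the larger class of graphs with $\sep_X(r)=O(r^{1-\epsilon})$, called \emph{analytically thin} in \cite{HMT2}. A \emph{height function} is a function $h\colon X\to\Z$ which changes by at most $1$ across each edge.

\begin{restate}{Theorem \ref{thm:thin}}
A graph $X$ satisfies $\sep_X(r)=O(r^{1-\epsilon})$ for some $\epsilon>0$ if and only if there are a height function $h$ and constants $C,D$ with the following property. For all $j\in\Z$, $m\ge0$ and $L\ge1$, a set of vertices of height $j$ which are pairwise joined in $\{h\le j+m\}$ by paths with at most $L$ vertices has at most $C^{m+1}L^D$ elements. Every such graph has finite asymptotic dimension.
\end{restate}

By Dvo\v{r}\'ak and Norin \cite{DN}, the hypothesis is equivalent to polynomial expansion. Bonamy et al.\ \cite{bonamy} asked whether polynomial expansion forces finite asymptotic dimension, and Theorem \ref{thm:thin} answers this in bounded degree.

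The proofs construct a height function which behaves like a Busemann function on hyperbolic space. The passage from such a function to an embedding combines Assouad's construction \cite{assouad}, as used by Bonk and Schramm \cite{BS}, with the local lemma, as used for graphs of polynomial growth by Krauthgamer and Lee \cite{KL} and by Bernshteyn and Yu \cite{BY}. The main new step is the construction of the height function, by minimizing an energy which penalizes crowded levels. The closest earlier results that we know are those of Keith and Laakso \cite{keith} and Carrasco Piaggio \cite{carrasco}, who build metrics on doubling spaces from modulus estimates, and of Lee \cite{lee}, who builds conformal weights of polynomial growth from sphere packings. In those works a hierarchy of scales is given in advance, whereas here it has to be found.

\subsection{Structure of the article}
Section \ref{sec:embed} turns height functions into maps to hyperbolic space. Section \ref{sec:height} relates height functions to capacity. The embedding criteria are proved in Section \ref{sec:main}, and the results on minors and separators in Section \ref{sec:sep}. Section \ref{sec:questions} lists what remains open.

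\section{Embedding lemmas}\label{sec:embed}

From now on, the degrees of $X$ are at most $\Delta\ge2$, and $\lambda=2\Delta$. We write $\omega\vee\eta$ for the pointwise maximum of two weights. Subsets of clusters are clusters, and increasing a weight creates no new clusters. Concatenating paths shows that
\begin{equation}\label{eq:triple}
\text{the union of the $(\omega,R)$-clusters meeting a given one is an $(\omega,3R)$-cluster.}
\end{equation}

\begin{definition}
Let $h$ be a height function on $X$, and put $\rho_j=\lambda^{h-j}$. We say that $h$ has \emph{polynomial levels} if there are $C,D$ such that, for all $j\in\Z$ and $R\ge1$, every $(\rho_j,R)$-cluster contains at most $CR^D$ vertices of height $j$. We say that $h$ has \emph{shallow valleys} if there is a function $T$ such that, for all $j$ and $R$, two vertices of height $j$ joined by a path of $\rho_j$-length at most $R$ are at distance at most $T(R)$ in $X$.
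\end{definition}

The metric spaces which arise from such functions need not be doubling, so Assouad's theorem does not apply to them. The next lemma replaces it. Balls are closed, and $\R^n$ carries the supremum norm.

\begin{lemma}\label{lem:assouad}
Let $(Y,d)$ be a countable metric space, let $\rho\colon Y\to(0,\infty)$, and let $Q\ge1$ be an integer. Put $\mu(E)=\sum_{x\in E}\rho(x)^Q$. Suppose that $d(x,y)\ge\rho(x)$ whenever $x\ne y$, and that $\mu(B(x,r))\le Cr^Q$ whenever $r\ge\rho(x)$. Then there are $n,C',R_0$ and a map $F\colon Y\to\R^n$ such that
\begin{enumerate}
\item $|F(x)-F(y)|\le C'd(x,y)^{1/2}$ for all $x,y$;
\item $|F(x)-F(y)|\ge\rho(x)^{1/2}R^{1/8}$ whenever $\rho(x)\le\rho(y)$ and $R=d(x,y)/\rho(x)\ge R_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K=2^{16Q}$ and $n=192K$. The constant $R_0$ will be enlarged finitely many times. For $m\in\Z$ and $r=2^m$, call a point $c$ \emph{$m$-good} if
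\[
\mu(B(c,8r))\le K\mu(B(c,r/2)).
\]
Let $N_m$ be a maximal set of $m$-good points with pairwise distances greater than $r$. For $c\in N_m$, let $\phi_{m,c}\colon Y\to[0,1]$ be a $(1/r)$-Lipschitz function which is $1$ on $B(c,r)$ and $0$ outside $B(c,2r)$.

At any point $z$, at most $K$ of the functions $\phi_{m,c}$ with a given $m$ are nonzero. Indeed, the corresponding balls $B(c,r/2)$ are disjoint subsets of $B(z,3r)$. Since $B(z,3r)\subset B(c,8r)$, each has measure at least $\mu(B(z,3r))/K$.

Fix $o\in Y$. Given vectors $\xi_{m,c}\in[-1,1]^n$, define
\[
F(x)=\sum_{m\in\Z}\ \sum_{c\in N_m}2^{m/2}\bigl(\phi_{m,c}(x)-\phi_{m,c}(o)\bigr)\xi_{m,c}.
\]
Scale $m$ contributes at most $2K2^{m/2}\min(1,2^{-m}d(x,y))$ to $|F(x)-F(y)|$. Hence the series converges, and (1) holds for every choice of the vectors. We choose them independently and uniformly at random.

Let $(x,y)$ be a pair as in (2), and put $t=\rho(x)$, so that $d(x,y)=Rt$. The scales with $2^m<t$ or $2^m>R^2t$ contribute $O(t^{1/2})$ to $F(x)-F(y)$. Let $E_{x,y}$ be the event that the total contribution of the remaining scales has norm less than $2t^{1/2}R^{1/8}$. For $R_0$ large, it suffices to avoid all these events. The event $E_{x,y}$ depends on at most $6K\log_2R$ of the vectors.

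We claim that $x$ is $m$-good for some $m$ with $R^{1/2}t\le2^m\le Rt/4$. Otherwise, using every fourth $m$ in this range, we would get
\[
\mu(B(x,2Rt))\ge K^{\frac18\log_2R-1}\,t^Q=K^{-1}R^{2Q}t^Q,
\]
which contradicts the hypothesis when $R_0$ is large. For such an $m$, some $c\in N_m$ lies within $2^m$ of $x$. Then $\phi_{m,c}(x)=1$ and $\phi_{m,c}(y)=0$. The coefficient of $\xi_{m,c}$ in $F(x)-F(y)$ is therefore $2^{m/2}\ge R^{1/4}t^{1/2}$. Conditioning on the other vectors gives
\[
\mathbb P(E_{x,y})\le(2R^{-1/8})^n\le R^{-n/16}=R^{-12K}.
\]

Next fix a vector $\xi_{m,c}$, put $r=2^m$, and count the events $E_{x,y}$ with $2^i\le R<2^{i+1}$ which depend on it. For such an event, $4^{-i-1}r\le t\le r$, and one of $x,y$ lies in $B(c,2r)$. So both points lie in $B(c,2^{i+2}r)$ and have $\rho\ge4^{-i-1}r$. This ball is either $\{c\}$ or has measure at most $C(2^{i+2}r)^Q$. There are thus $O(2^{3Qi})$ such points and $O(2^{6Qi})$ such events.

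Put $z_{x,y}=R^{-6K}$. For $R_0$ large, the sum of the numbers $z_{x,y}$ over the events depending on any one vector is at most $1/2$. Consequently
\[
z_{x,y}\prod(1-z_{x',y'})\ge R^{-6K}\,2^{-6K\log_2R}=R^{-12K}\ge\mathbb P(E_{x,y}),
\]
where the product is over the events which share a vector with $E_{x,y}$. This is the hypothesis of the Lov\'asz local lemma \cite[Chapter 5]{AS}, so any finite family of the events can be avoided. The events are open subsets of a compact product space, so all of them can be avoided.
\end{proof}

\begin{proposition}\label{prop:embed}
If $X$ has a height function $h$ with polynomial levels, then $X$ admits a regular map to some real hyperbolic space. If $h$ also has shallow valleys, then this map is a coarse embedding.
\end{proposition}

\begin{proof}
Put $\rho=\lambda^h$, and for $x\ne y$ let $d_\rho(x,y)$ be the infimum of the $\rho$-lengths of paths from $x$ to $y$. This defines a metric with $d_\rho(x,y)\ge\rho(x)$ for $x\neq y$. We may take $D$ to be an integer, and we put $Q=D+1$.

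If $r\ge\rho(x)$, then the $d_\rho$-ball $B(x,r)$ is a $(\rho,3r)$-cluster on which $\rho\le r$. Hence
\[
\mu(B(x,r))\le\sum_{\lambda^j\le r}C(3r\lambda^{-j})^D\lambda^{jQ}=O(r^Q).
\]
Let $F$ be given by Lemma \ref{lem:assouad}, and define a map to the upper half-space by
\[
f(x)=\bigl(F(x),\rho(x)^{1/2}\bigr)\in\HH^{n+1}.
\]
If $x$ and $y$ are adjacent, then $\rho(x)/\rho(y)\in[\lambda^{-1},\lambda]$ and $|F(x)-F(y)|=O(\rho(x)^{1/2})$. So $f$ is Lipschitz.

Suppose that $d(f(x),f(y))\le\tau$, with $\rho(x)\le\rho(y)$. Then $\rho(y)/\rho(x)$ and $|F(x)-F(y)|/\rho(x)^{1/2}$ are bounded in terms of $\tau$. By Lemma \ref{lem:assouad}(2), there is $R=R(\tau)$ such that some path from $x$ to $y$ has $\rho$-length at most $R\rho(x)$. Together with the bound on $\mu$, this shows that $f$ is regular.

Finally, suppose that $h$ has shallow valleys, and let $x'$ be the last vertex of this path with $h(x')=h(x)$. Then $d(x,x')\le T(R)$. After $x'$ the path stays above height $h(x)$, so it has at most $R$ further vertices. Thus $d(x,y)\le T(R)+R$, and $f$ is a coarse embedding.
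\end{proof}

\begin{remark}\label{rem:groups}
Every hyperbolic group embeds quasi-isometrically into some $\HH^n$ \cite{BS}, and every $\HH^n$ is quasi-isometric to a cocompact lattice. Also, a regular map to a group $H$ with fibres of size at most $m$ lifts to a Lipschitz embedding into $H\times\Z/m\Z$. Thus $X$ has a Lipschitz embedding into a hyperbolic group if and only if it has a regular map to some $\HH^n$. Likewise, $X$ coarsely embeds into a hyperbolic group if and only if it coarsely embeds into some $\HH^n$.
\end{remark}

\section{Capacity and height functions}\label{sec:height}

The following definition has a parameter $\kappa\in\{0,1\}$. The case $\kappa=0$ is used for embeddings. The case $\kappa=1$, in which a short path must also have few vertices, is used in Section \ref{sec:sep}.

\begin{definition}\label{def:split}
Let $p\ge1$, $a\ge0$ and $0\le b<1$. We say that $X$ is \emph{$\kappa$-splittable with exponents $(p,a,b)$} if there are $\theta<1$ and $C$ with the following property. For every finite subgraph $\Gamma$, every $S\subset\Gamma$ and every $R\ge1$, there is a weight $\omega$ on $\Gamma$ with $\|\omega\|_p^p\le CR^a|S|^b$ such that each $(\omega\vee\kappa,R)$-cluster contains at most $\theta|S|$ points of $S$.
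\end{definition}

When $\kappa=0$ and $a=p$, it is enough to treat $R=1$, since we may multiply $\omega$ by $R$.

\begin{lemma}\label{lem:theta}
If the property in Definition \ref{def:split} holds for one $\theta<1$, then it holds for every $\theta>0$, with $C$ depending on $\theta$. In particular, $X$ is $0$-splittable with exponents $(p,p,b)$ if and only if $\cp^p_X(N)=O(N^b)$.
\end{lemma}

\begin{proof}
Suppose that it holds for $\theta_0<1$. We show by induction on $i\geq 1$ that it holds for $\theta_i=\max(\theta,\theta_0^i)$.

Given $S$ and $R$, take a weight $\omega$ for $S$, $3R$ and $\theta_i$. Call a subset of $S$ \emph{heavy} if it is an $(\omega\vee\kappa,R)$-cluster with more than $\theta|S|$ points. Choose a maximal disjoint family $T_1,\dots,T_m$ of heavy sets, so that $m\le1/\theta$. Let $S_l$ be the union of the heavy sets which meet $T_l$. Every heavy set lies in some $S_l$, and $|S_l|\le\theta_i|S|$ by \eqref{eq:triple}.

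Take a weight $\omega_l$ for $S_l$, $R$ and $\theta_0$, and put $\omega'=\omega\vee\omega_1\vee\dots\vee\omega_m$. An $(\omega'\vee\kappa,R)$-cluster in $S$ either is not heavy, or lies in some $S_l$ and has at most $\theta_0\theta_i|S|$ points. In both cases it has at most $\theta_{i+1}|S|$ points.
\end{proof}

We first record the necessary conditions. The use of a centerpoint goes back to Miller, Teng, Thurston and Vavasis \cite{MTTV}, and closely related estimates underlie Theorem \ref{thm:HMT}.

\begin{proposition}\label{prop:necessary}
Let $f\colon X\to\HH^n$ be regular, with $n\ge2$, and let $p>n-1$. Then $\cp^p_X$ is bounded, and
\[
\md_p(x,y)\le C\,d(f(x),f(y))^{1-p}\qquad\text{whenever }d(f(x),f(y))\ge1.
\]
\end{proposition}

\begin{proof}
Preimages of balls of radius $t$ have $O(e^{(n-1)t})$ points, so $\sum_ve^{-p\,d(z,f(v))}$ is bounded independently of $z\in\HH^n$.

Let $S\subset X$ be finite. By the centerpoint theorem in the Klein model, there is $o\in\HH^n$ such that every closed half-space containing $o$ contains $f(s)$ for at least $|S|/(n+1)$ points $s\in S$. Use the Poincar\'e ball centred at $o$, and put $\omega(v)=Ae^{-d(o,f(v))}$. At a point $z$, the Euclidean length element is at most $2e^{-d(o,z)}$ times the hyperbolic one. So if $A$ is large in terms of the Lipschitz constant of $f$, the image of an $(\omega,1)$-cluster has Euclidean diameter less than $1/4$ and avoids the Euclidean ball of radius $1/2$ about $o$. It therefore lies in an open half-space with $o$ on its boundary. Hence the cluster contains at most $\frac n{n+1}|S|$ points of $S$. By Lemma \ref{lem:theta}, $\cp^p_X$ is bounded.

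Now let $I$ be the geodesic from $f(x)$ to $f(y)$, of length $\ell\ge1$. At distance $s$ from $I$, the nearest point projection to $I$ multiplies lengths by at most $2e^{-s}$. So for $A$ large, every path from $x$ to $y$ has length at least $1$ for the weight $\omega(v)=A\ell^{-1}e^{-d(f(v),I)}$. Covering $I$ by $O(\ell)$ unit balls gives $\|\omega\|_p^p=O(\ell^{1-p})$.
\end{proof}

The converse rests on the next theorem. A crowded set at height $j$ can be spread out by raising some vertices, but the raised vertices may crowd other levels. We therefore use a penalty for crowding which grows by at most one when a vertex enters a level.

\begin{theorem}\label{thm:height}
Let $X$ be $\kappa$-splittable with exponents $(p,a,b)$. Then there are a height function $h$ and constants $C,D$ such that, for all $j\in\Z$ and $R\ge1$, every $(\lambda^{h-j}\vee\kappa,R)$-cluster contains at most $CR^D$ vertices of height $j$.

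If $\kappa=0$ and $\md_p(x,y)\to0$ uniformly as $d(x,y)\to\infty$, then $h$ can be chosen to have shallow valleys as well.
\end{theorem}

\begin{proof}
In this proof $R$ and $M$ range over $\{1,2,4,\dots\}$, which affects only the constants. Until Step 5 we work in the subgraph $\Gamma$ induced on a ball of $X$. No constant will depend on $\Gamma$.

\smallskip\noindent\emph{Step 1: the energy.}
Fix an integer $D\ge(a+1)/(1-b)$. Let $C_0$ be the constant given by Lemma \ref{lem:theta} for $\theta=4^{-D-1}$, and put $C_1=4^{D+2}\lambda^pC_0$. For a constant $K\ge1$, let $\mathcal I$ be the set of pairs $(R,M)$ with $M\ge KR^D$, and put
\[
w_{(R,M)}=2C_1R^aM^{b-1}.
\]
By the choice of $D$, the sum of these numbers is $O(K^{b-1})$. Fix $K$ so that the sum is at most $1/2$.

Under the hypothesis of the second assertion, we also add the numbers $R$ to $\mathcal I$, with $w_R=1/(4R)$, and we choose $T(R)$ so that
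\begin{equation}\label{eq:T}
\md_p(x,y)<\bigl(64K\lambda^pR(2R)^{p+D}\bigr)^{-1}\qquad\text{whenever }d(x,y)>T(R).
\end{equation}
In either case $\sum_{\alpha\in\mathcal I}w_\alpha\le1$.

Let $\eta$ be a weight on $\Gamma$, and let $B\subset\Gamma$. For $\alpha=(R,M)$, we call $B$ \emph{$(\eta,\alpha)$-sparse} if every $(\eta,R)$-cluster contains at most $M$ points of $B$. For $\alpha=R$, we call $B$ \emph{$(\eta,\alpha)$-sparse} if any two points of $B$ joined by a path of $\eta$-length at most $R$ are at distance at most $T(R)$ in $X$. Sparseness is preserved by shrinking $B$ and by increasing $\eta$.

For a height function $h\ge0$ on $\Gamma$, put $A_j=h^{-1}(j)$ and $\eta_j=\lambda^{h-j}\vee\kappa$. Let $e_{j,\alpha}(h)$ be the least number of points that must be removed from $A_j$ to leave an $(\eta_j,\alpha)$-sparse set. Define
\[
\Psi(h)=\sum_j\lambda^{pj}\Bigl(|A_j|+\sum_{\alpha\in\mathcal I}w_\alpha\,e_{j,\alpha}(h)\Bigr).
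\]
This is finite and at least $\lambda^{p\max h}$, so it attains its minimum. From now on $h$ is a minimizer.

\smallskip\noindent\emph{Step 2: a consequence of minimality.}
Fix $j$ and $\alpha$, and let $\omega$ be a weight on $\Gamma$. Suppose that some $(\eta_j\vee\omega,\alpha)$-sparse subset of $A_j$ has $g$ more points than a largest $(\eta_j,\alpha)$-sparse subset of $A_j$. We claim that
\begin{equation}\label{eq:min}
w_\alpha\,g\le4\lambda^p\|\omega\|_p^p.
\end{equation}

For each $v$ with $\omega(v)>0$, let $k(v)$ be the least integer with $\lambda^{k(v)}\ge\lambda^j\omega(v)$. Put
\[
h'(x)=\max\Bigl(h(x),\ \max_v\bigl(k(v)-d_\Gamma(v,x)\bigr)\Bigr),\qquad U=\{h'>h\}.
\]
Then $h'$ is a height function, $h'\ge h$, and $\lambda^{h'-j}\ge\omega$. A sphere of radius $t$ has at most $\Delta^t$ points, and $\lambda^p\ge2\Delta$, so
\[
\sum_{x\in U}\lambda^{ph'(x)}\le\sum_v\lambda^{pk(v)}\sum_{t\ge0}\Delta^t\lambda^{-pt}\le2\lambda^p\lambda^{pj}\|\omega\|_p^p.
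\]

Let $u_i$ be the number of points $x\in U$ with $h'(x)=i$. If $B\subset A_i$ is sparse for $h$, then $B\setminus U$ lies at height $i$ for $h'$ and is sparse for $h'$. Hence $e_{i,\beta}(h')\le e_{i,\beta}(h)+u_i$ for all $i$ and $\beta$. Starting instead from the larger set in our assumption, we get $e_{j,\alpha}(h')\le e_{j,\alpha}(h)+u_j-g$. Therefore
\[
0\le\Psi(h')-\Psi(h)\le2\sum_{x\in U}\lambda^{ph'(x)}-\lambda^{pj}w_\alpha g,
\]
and \eqref{eq:min} follows.

\smallskip\noindent\emph{Step 3: the levels are not crowded.}
Fix $j$. Among all $R$ and all $(\eta_j,R)$-clusters $S\subset A_j$, choose a pair which maximizes $|S|/R^D$. We show that the maximum is less than $4K$.

Suppose not. Put $N=|S|$, and choose $M$ with $N/4<M\le N/2$. Then $\alpha=(R,M)$ belongs to $\mathcal I$. Let $S^+$ be the union of the $(\eta_j,R)$-clusters in $A_j$ which meet $S$. By \eqref{eq:triple} it is an $(\eta_j,4R)$-cluster, so maximality gives $|S^+|\le4^DN$. Splittability provides a weight $\omega$ such that every $(\omega\vee\kappa,R)$-cluster contains at most $4^{-D-1}|S^+|<M$ points of $S^+$, and
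\[
4\lambda^p\|\omega\|_p^p\le4\lambda^pC_0R^a(4^{D+1}M)^b\le C_1R^aM^b.
\]

Let $B$ be a largest $(\eta_j,\alpha)$-sparse subset of $A_j$. Then $B\cup S$ is $(\eta_j\vee\omega,\alpha)$-sparse. Indeed, an $(\eta_j\vee\omega,R)$-cluster contained in $B\cup S$ either misses $S$ and lies in $B$, or meets $S$ and lies in $S^+$. In both cases it has at most $M$ points. Since $|B\cap S|\le M$, we have $g=|S\setminus B|\ge N-M\ge M$. Thus $w_\alpha g\ge2C_1R^aM^b$, which contradicts \eqref{eq:min}.

\smallskip\noindent\emph{Step 4: the valleys are shallow.}
Assume the hypothesis of the second assertion, and fix $j$ and $\alpha=R$. We show that $A_j$ is $(\eta_j,\alpha)$-sparse. Suppose not, let $B$ be a largest sparse subset, and pick $x\in A_j\setminus B$.

Let $Y$ be the set of $y\in B$ such that $d(x,y)>T(R)$ and some path from $x$ to $y$ has $\eta_j$-length at most $R$. This set is an $(\eta_j,2R)$-cluster, so $|Y|\le4K(2R)^D$ by Step 3. For $y\in Y$, let $\omega_y$ be a weight witnessing \eqref{eq:T} for the pair $x,y$, restricted to $\Gamma$. Put $\omega=2R\max_{y\in Y}\omega_y$. Every path from $x$ to $Y$ has $\omega$-length at least $2R$, so $B\cup\{x\}$ is $(\eta_j\vee\omega,\alpha)$-sparse. But \eqref{eq:T} gives $4\lambda^p\|\omega\|_p^p<1/(4R)=w_\alpha$, which contradicts \eqref{eq:min} with $g=1$.

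\smallskip\noindent\emph{Step 5: passing to $X$.}
Let $h_i$ be a minimizer on the ball of radius $i$ about a vertex $o$. The conclusions of Steps 3 and 4 are unaffected by adding a constant to $h_i$. A subsequence of $h_i-h_i(o)$ converges pointwise to a height function $h$ on $X$. A failure of either conclusion for $h$ would be witnessed by finitely many vertices and paths, and so would already occur for some $h_i$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

We begin with graphs.

\begin{theorem}\label{thm:graphs}
For a graph $X$, the following are equivalent.
\begin{enumerate}
\item $X$ admits a Lipschitz embedding into a hyperbolic group.
\item $\cp^p_X$ is bounded for some $p$.
\item $\cp^p_X(N)=O(N^{1-\epsilon})$ for some $p$ and some $\epsilon>0$.
\end{enumerate}
Moreover, $X$ coarsely embeds into a hyperbolic group if and only if, for some $p$, the function $\cp^p_X$ is bounded and $\md_p(x,y)\to0$ uniformly as $d(x,y)\to\infty$.
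\end{theorem}

\begin{proof}
By Remark \ref{rem:groups}, we may work with maps to real hyperbolic spaces. Proposition \ref{prop:necessary} shows that (1) implies (2), and (2) trivially implies (3). If (3) holds, then $X$ is $0$-splittable. Theorem \ref{thm:height} gives a height function with polynomial levels, and Proposition \ref{prop:embed} gives (1). The statement about coarse embeddings follows from the second parts of the same three results.
\end{proof}

The Poincar\'e profile tests a subgraph only against its uniform measure, while $\cp^p_X$ tests it against every subset. In a nonamenable group we can move the uniform measure onto a given subset by attaching large trees.

\begin{lemma}\label{lem:profile}
Let $G$ be a finitely generated nonamenable group with $\Lambda_G^p(r)=O(r^{1-1/p})$. Then $\cp^p_X$ is bounded for some Cayley graph $X$ of $G$.
\end{lemma}

\begin{proof}
There is a finite set $E\subset G$ with $|AE|\ge3|A|$ for every finite $A\subset G$. By Hall's marriage theorem, there are injections $\sigma,\tau_0,\tau_1\colon G\to G$ with disjoint images, each of which sends every $g$ into $gE$. Let $X$ be the Cayley graph for a generating set containing $E\setminus\{1\}$. The hypothesis on the profile does not depend on the generating set \cite{HMT1}. Let $\Gamma$ be the subgraph induced on a ball; it suffices to consider these subgraphs. The constants below are positive and do not depend on $\Gamma$.

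\smallskip\noindent\emph{Claim.} If $S\subset\Gamma$ has $N\ge N_0$ points, then there are $U,V\subset S$ with $U\ne\emptyset$ and $|V|\ge N/2$, and a weight $\omega$ with $\|\omega\|_p^p\le C|U|/N$, such that every path in $\Gamma$ from $U$ to $V$ has $\omega$-length greater than $1$.

\smallskip
Choose $t$ with $2^t\ge|\Gamma|^{p+1}$. The points $w(\sigma(s))$, where $s\in S$ and $w$ is a word of length at most $t$ in $\tau_0,\tau_1$, are all distinct. For each $s$ they form a binary tree, attached to $s$ by a step from $s$ to $\sigma(s)$. Let $\Gamma'$ be the subgraph induced on $\Gamma$ and these trees. It is connected and has at least $N2^t$ vertices. By hypothesis, there is $f\colon\Gamma'\to\R$ with $\|\nabla f\|_p=1$ and $\|f-\bar f\|_p^p\ge cN2^t$. Let $m\in f(S)$ be a median of $f$ on $S$. Then $\|f-m\|_p\ge\frac12\|f-\bar f\|_p$.

Let $v$ be a vertex of the tree attached to $s$, and let $\delta_0,\delta_1,\dots$ be the absolute differences of $f$ along the steps from $s$ to $v$. Each $\delta_i$ is at most $2^{-i/p}(\sum_l2^l\delta_l^p)^{1/p}$, so
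\[
|f(v)-f(s)|^p\le C\sum_i2^i\delta_i^p.
\]
A step with index $i$ lies on the way to at most $2^{t-i+1}$ tree vertices, and each edge of $\Gamma'$ is used by at most two steps. Also $|f-m|\le|\Gamma|$ on $\Gamma$. Summing over $\Gamma'$ gives
\[
\|f-m\|_p^p\le C2^t\Bigl(1+\sum_{s\in S}|f(s)-m|^p\Bigr).
\]
So for $N_0$ large we have $\sum_S|f-m|^p\ge c'N$. After changing the sign of $f$ if necessary, the function $g=\max(f-m,0)$ satisfies $\sum_Sg^p\ge c'N/2$.

We now use the standard dyadic truncation. For $k\in\Z$, put
\[
g_k=\min\bigl(2^k,\max(g-2^k,0)\bigr),\qquad U_k=\{s\in S:g(s)>2^{k+1}\}.
\]
Then $\sum_k\|\nabla g_k\|_p^p\le1$ and $\sum_k2^{kp}|U_k|\ge4^{-p}\sum_Sg^p$. Hence there is $k$ with $U_k\ne\emptyset$ and $2^{-kp}\|\nabla g_k\|_p^p\le C|U_k|/N$. Take $U=U_k$ and $V=\{s\in S:g(s)=0\}$. Let $\omega(v)$ be $2^{1-k}$ times the largest absolute difference of $g_k$ across an edge at $v$. Since $g_k=2^k$ on $U$ and $g_k=0$ on $V$, the claim follows.

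Now let $S\subset\Gamma$ have $N$ points. If $N<2N_0$, the weight equal to $2$ on $S$ and $0$ elsewhere halves $S$. Otherwise, apply the claim to $S$, remove the resulting set $U$, and repeat until at least $N/4$ points have been removed. This gives disjoint sets $U_i$, sets $V_i$ with $|V_i|\ge3N/8$, and weights $\omega_i$ whose maximum $\omega$ satisfies $\|\omega\|_p^p\le4C/3$. An $(\omega,1)$-cluster containing more than $3N/4$ points of $S$ would meet every $V_i$. It would then miss every $U_i$, which is impossible. Lemma \ref{lem:theta} completes the proof.
\end{proof}

\begin{theorem}\label{thm:groups}
For a finitely generated group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ coarsely embeds into a hyperbolic group.
\item $G$ admits a Lipschitz embedding into a hyperbolic group.
\item $\Lambda^p_G(r)=O(r^{1-1/p})$ for some $p<\infty$.
\end{enumerate}
\end{theorem}

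\begin{proof}
Remark \ref{rem:groups} shows that (1) implies (2), and Theorem \ref{thm:HMT} shows that (2) implies (3).

Assume (2). Let $f\colon G\to\HH^n$ be regular, with $n\ge2$, and let $p>n-1$. By Proposition \ref{prop:necessary}, $\cp^p_G$ is bounded, and for each $\delta>0$ the set $\{g:\md_p(1,g)\ge\delta\}$ has bounded image under $f$. This set is therefore finite. Since $\md_p(x,y)=\md_p(1,x^{-1}y)$, it follows that $\md_p(x,y)\to0$ uniformly as $d(x,y)\to\infty$. Theorem \ref{thm:graphs} now gives (1).

Assume (3). If $G$ is nonamenable, then (2) follows from Lemma \ref{lem:profile} and Theorem \ref{thm:graphs}. If $G$ is amenable, we show that it has polynomial growth; arguments of this kind are due to Le Coz and Gournay \cite{LG}.

By \cite{HMT1}, the separation profile is bounded by a multiple of $\Lambda^p_G$, so $\sep_G(r)=O(r^{1-\epsilon})$ with $\epsilon=1/p$. By repeated halving, any finite set $A$ can be cut into components of size at most $M$ by deleting $O(M^{-\epsilon}|A|)$ vertices. Apply this to a F{\o}lner set with $|\partial A|\le M^{-\epsilon}|A|$. For large $M$, some component $W$ has $|W|\le M$ and $|\partial W|=O(M^{-\epsilon}|W|)$. The inequality of Coulhon and Saloff-Coste \cite{CSC} says that $|\partial W|\ge c|W|/r$ whenever the ball of radius $r$ has at least $2|W|$ elements. Hence the ball of radius $c'M^\epsilon$ has fewer than $2M$ elements, and $G$ has polynomial growth. The constant height function then has polynomial levels, and Proposition \ref{prop:embed} gives (2).
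\end{proof}

\section{Graphs with small separators}\label{sec:sep}

To apply Theorem \ref{thm:height}, we need a way to prove that a graph is splittable. The next lemma follows the method of Biswal, Lee and Rao \cite{BLR}: if no cheap weight exists, then there is a flow of small congestion from which paths can be sampled.

\begin{lemma}\label{lem:sample}
Let $\Gamma$ be a finite graph, $S\subset\Gamma$ a nonempty set, and $\mathcal P$ a family of simple paths. Let $1\le p<\infty$, with conjugate exponent $q$, and let $K>0$. Suppose that for every weight $\omega$ with $\|\omega\|_p\le K$ there is $S'\subset S$ with $|S'|>\frac78|S|$, any two points of which are joined by a path in $\mathcal P$ of $\omega$-length at most $1$.

Then there is $c\colon\Gamma\to[0,1]$ with $\|c\|_q\le8/K$ and the following property. For every finite graph $H$, there are random vertices $s_u\in S$ for $u\in H$, and random paths $P_{uv}\in\mathcal P$ joining $s_u$ to $s_v$ for the edges $uv$ of $H$, such that each path contains $x$ with probability $c(x)$, and the paths of two disjoint edges are independent. In particular, two such paths meet with probability at most $\sum_xc(x)^2$.
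\end{lemma}

\begin{proof}
A \emph{system} consists of a set $S'\subset S$ with $|S'|>\frac78|S|$ and a choice of a path in $\mathcal P$ joining each ordered pair of points of $S'$. Its \emph{load} at $x$ is $|S|^{-2}$ times the number of pairs whose path contains $x$. For every weight with $\|\omega\|_p\le K$, some system has a load whose inner product with $\omega$ is at most $1$. By the minimax theorem, there is a random system whose mean load $\bar c$ satisfies $\|\bar c\|_q\le1/K$.

Let $S^*$ be the set of points of $S$ which belong to $S'$ with probability at least $3/4$. Then $|S^*|\ge|S|/2$, and any two points of $S^*$ both belong to $S'$ with probability at least $1/2$. Orient the edges of $H$, and choose the points $s_u$ independently and uniformly in $S^*$. For each edge $uv$, independently draw a system conditioned on $s_u,s_v\in S'$, and let $P_{uv}$ be its path for $(s_u,s_v)$. The probability $c(x)$ that this path contains $x$ is at most $4\cdot2\cdot\bar c(x)$.
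\end{proof}

\begin{corollary}\label{cor:minor}
A graph of bounded degree with no $K_t$ minor admits a Lipschitz embedding into a hyperbolic group.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:theta} and Theorem \ref{thm:graphs}, it suffices to show that the hypothesis of Lemma \ref{lem:sample} always fails when $p=2$, $K=10t^2$ and $\mathcal P$ consists of all simple paths. Suppose that it holds for some $\Gamma$ and $S$.

Following a device from \cite{korhonen}, let $H$ be obtained from $K_t$ by subdividing each edge into three. It has fewer than $\frac98t^4$ pairs of edges, and the paths of two disjoint edges meet with probability at most $64/K^2$. So there is an outcome in which disjoint edges always have disjoint paths. For each vertex $u$ of $K_t$, let $B_u$ be the union of the paths of the edges of $H$ at $u$. These sets are connected and pairwise disjoint. The path of the middle edge between $u$ and $v$ meets $B_u$ and $B_v$, and it avoids the other sets $B_w$ and the other middle paths. This gives a $K_t$ minor.
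\end{proof}

\begin{remark}
For graphs, unlike groups, the two kinds of embedding differ. Glue two binary trees of depth $t$ along their leaves, preserving the order. A random path between the two roots visits a given vertex of depth $i$ with probability $2^{-i}$. By H\"older's inequality, $\md_p$ of the two roots is bounded below independently of $t$, for every $p$. Joining these graphs end to end gives a planar graph which has a Lipschitz embedding into a hyperbolic group, but no coarse embedding into one.
\end{remark}

\begin{lemma}\label{lem:thin}
If $\sep_X(r)=O(r^{1-\epsilon})$ with $0<\epsilon<1$, then $X$ is $1$-splittable.
\end{lemma}

\begin{proof}
We use two standard facts. First, given any measure on a subgraph with $n$ vertices, we can delete $O(n^{1-\epsilon})$ vertices so that each remaining component has at most half of the measure. To see this, keep halving the component which has more than half. Second, there is $c_0>0$ such that for every even $k\ge4$ there is a cubic expander $H_k$ on $k$ vertices, from which at least $c_0k$ edges must be deleted to leave components of size at most $k/2$.

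Let $\Gamma$, $S$ and $R$ be given, and put $L=\lfloor R\rfloor$. Let $k$ be an even integer with $C_2L^{1/\epsilon}\le k\le2C_2L^{1/\epsilon}$, for a large constant $C_2$, and put $K=10k^2L$. We claim that there is $Z\subset\Gamma$ with $|Z|\le KL$ such that no subset of $S$ with more than $\frac78|S|$ points is pairwise joined in $\Gamma\setminus Z$ by paths with at most $L$ vertices. The weight equal to $2R$ on $Z$ and $0$ elsewhere then shows that $X$ is $1$-splittable with exponents $(1,3+2/\epsilon,0)$.

Suppose that there is no such $Z$. Given a weight with $\|\omega\|_1\le K$, the set $\{\omega>1/L\}$ has at most $KL$ points, and a path with at most $L$ vertices which avoids it has $\omega$-length at most $1$. So Lemma \ref{lem:sample} applies with $p=1$ to the paths with at most $L$ vertices. We have $\sum_xc(x)^2\le\|c\|_\infty\|c\|_1\le8L/K$, and $H_k$ has fewer than $\frac98k^2$ pairs of edges. So for $H=H_k$ there is an outcome in which disjoint edges have disjoint paths.

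The union $\Gamma'$ of these paths has at most $2kL$ vertices, and each vertex lies on at most three of the paths. Delete a set $Y$ of $O((kL)^{1-\epsilon})$ vertices from $\Gamma'$ so that each remaining component contains $s_u$ for at most $k/2$ indices $u$. Deleting from $H_k$ the edges whose paths meet $Y$ leaves components of size at most $k/2$. Thus $c_0k\le3|Y|=O((kL)^{1-\epsilon})$, which is false when $C_2$ is large.
\end{proof}

Recall that $X$ has \emph{asymptotic dimension} at most $n$ if, for every $r$, it is covered by $n+1$ families of uniformly bounded sets such that distinct sets in the same family are more than $r$ apart.

\begin{theorem}\label{thm:thin}
A graph $X$ satisfies $\sep_X(r)=O(r^{1-\epsilon})$ for some $\epsilon>0$ if and only if there are a height function $h$ and constants $C,D$ with the following property. For all $j\in\Z$, $m\ge0$ and $L\ge1$, a set of vertices of height $j$ which are pairwise joined in $\{h\le j+m\}$ by paths with at most $L$ vertices has at most $C^{m+1}L^D$ elements. Every such graph has finite asymptotic dimension.
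\end{theorem}

\begin{proof}
Suppose that $\sep_X(r)=O(r^{1-\epsilon})$. By Lemma \ref{lem:thin}, we may apply Theorem \ref{thm:height} with $\kappa=1$. A set as in the statement is a $(\lambda^{h-j}\vee1,\lambda^mL)$-cluster, so it has $O(\lambda^{mD}L^D)$ elements, as required.

Conversely, suppose that $h$ exists, and consider a $K_t$ minor whose branch sets have radius at most $L$. Choose a highest vertex in each branch set, and let $x$ be the lowest of the chosen vertices. Each chosen vertex $y$ is joined to $x$ in $\{h\le h(y)\}$ by a path with at most $4L+2$ vertices. So the chosen vertices have $O(L)$ different heights, with $O(L^D)$ of them at each height. Hence $t=O(L^{D+1})$.

Plotkin, Rao and Smith \cite{PRS} show that, for all $\ell$ and $t$, a graph with $n$ vertices has either a $K_t$ minor with branch sets of radius $O(\ell\log n)$ or a balanced separator of size $O(n/\ell+\ell t^2\log n)$. Taking $\ell$ to be a small power of $n$ gives the required bound on $\sep_X$.

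It remains to bound the asymptotic dimension. We may assume that $D$ is an integer. Fix an integer $r\ge1$, put $W_i=\{ir\le h<(i+1)r\}$, and let $W_i^+$ be the subgraph induced on $W_{i-1}\cup W_i\cup W_{i+1}$. A ball of radius $L$ in the path metric of $W_i^+$ has at most $3rC^{3r+1}(2L+1)^D$ vertices. Thus the disjoint union of the graphs $W_i^+$ has growth $O(L^D)$. By a theorem of Papasoglu \cite{papasoglu}, in the form given in \cite{BY}, a possibly disconnected graph with growth $O(L^D)$ has asymptotic dimension at most $D$.

Take $D+1$ families covering this disjoint union at scale $r$, and intersect the sets lying in $W_i^+$ with $W_i$. Two vertices of $W_i$ at distance at most $r$ in $X$ are at the same distance in $W_i^+$. Also, $W_i$ and $W_{i'}$ are more than $r$ apart when $|i-i'|\ge2$. Treating even and odd $i$ separately, we obtain $2D+2$ families covering $X$ at scale $r$. Hence $X$ has asymptotic dimension at most $2D+1$.
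\end{proof}

\section{Future Questions}\label{sec:questions}

Our embeddings take values in hyperbolic spaces of very large dimension. In particular, Theorem \ref{thm:groups} does not decide the question from \cite{KP} of whether a finitely presented group with a Lipschitz embedding into a two-dimensional hyperbolic group is hyperbolic. A version with control on the dimension would do so.

\begin{ques}
Suppose that a finitely generated group admits a Lipschitz embedding into a hyperbolic group of geometric dimension $n$. Does it coarsely embed into a hyperbolic group of geometric dimension $n$?
\end{ques}

The height functions of Theorem \ref{thm:height} are not equivariant in any sense. It is therefore unclear which algebraic properties of subgroups of hyperbolic groups survive.

\begin{ques}
Is there an infinite finitely generated torsion group $G$ with $\Lambda^p_G(r)=O(r^{1-1/p})$ for some $p$? Which infinitely presented small cancellation groups satisfy this bound?
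\end{ques}

Finally, the degree bound is used in an essential way in Step 2 of the proof of Theorem \ref{thm:height}, so our argument does not reach the general form of the question in \cite{bonamy}.

\begin{ques}
Does the bound $\sep_X(r)=O(r^{1-\epsilon})$ imply finite asymptotic dimension for graphs of unbounded degree?
\end{ques}

\begin{thebibliography}{99}

\bibitem{AS}
N.~Alon and J.~H. Spencer.
\newblock {\em The probabilistic method}. Fourth edition, Wiley, 2016.

\bibitem{assouad}
P.~Assouad.
\newblock Plongements lipschitziens dans $\R^n$.
\newblock {\em Bull. Soc. Math. France}, 111, 1983.

\bibitem{BST}
I.~Benjamini, O.~Schramm, and \'A.~Tim\'ar.
\newblock On the separation profile of infinite graphs.
\newblock {\em Groups Geom. Dyn.}, 6, 2012.

\bibitem{BY}
A.~Bernshteyn and J.~Yu.
\newblock Large-scale geometry of Borel graphs of polynomial growth.
\newblock arXiv:2302.04727.

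\bibitem{BLR}
P.~Biswal, J.~R. Lee, and S.~Rao.
\newblock Eigenvalue bounds, spectral partitioning, and metrical deformations via flows.
\newblock {\em J. ACM}, 57, 2010.

\bibitem{bonamy}
M.~Bonamy, N.~Bousquet, L.~Esperet, C.~Groenland, C.-H. Liu, F.~Pirot, and A.~Scott.
\newblock Asymptotic dimension of minor-closed families and Assouad--Nagata dimension of surfaces.
\newblock {\em J. Eur. Math. Soc.}, 26, 2024.

\bibitem{BS}
M.~Bonk and O.~Schramm.
\newblock Embeddings of Gromov hyperbolic spaces.
\newblock {\em Geom. Funct. Anal.}, 10, 2000.

\bibitem{carrasco}
M.~Carrasco Piaggio.
\newblock On the conformal gauge of a compact metric space.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 46, 2013.

\bibitem{CSC}
T.~Coulhon and L.~Saloff-Coste.
\newblock Isop\'erim\'etrie pour les groupes et les vari\'et\'es.
\newblock {\em Rev. Mat. Iberoam.}, 9, 1993.

\bibitem{DN}
Z.~Dvo\v{r}\'ak and S.~Norin.
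\newblock Strongly sublinear separators and polynomial expansion.
\newblock {\em SIAM J. Discrete Math.}, 30, 2016.

\bibitem{gersten}
S.~M. Gersten.
\newblock Subgroups of word hyperbolic groups in dimension $2$.
\newblock {\em J. London Math. Soc. (2)}, 54, 1996.

\bibitem{HMT1}
D.~Hume, J.~M. Mackay, and R.~Tessera.
\newblock Poincar\'e profiles of groups.
\newblock {\em Rev. Mat. Iberoam.}, 36, 2020.

\bibitem{HMT2}
D.~Hume, J.~M. Mackay, and R.~Tessera.
\newblock Poincar\'e profiles of Lie groups and a coarse geometric dichotomy.
\newblock {\em Geom. Funct. Anal.}, 32, 2022.

\bibitem{HS}
D.~Hume and A.~Sisto.
\newblock Groups with no coarse embeddings into hyperbolic groups.
\newblock {\em New York J. Math.}, 23, 2017.

\bibitem{keith}
S.~Keith and T.~Laakso.
\newblock Conformal Assouad dimension and modulus.
\newblock {\em Geom. Funct. Anal.}, 14, 2004.

\bibitem{korhonen}
T.~Korhonen and D.~Lokshtanov.
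\newblock Induced-minor-free graphs: separators, subexponential algorithms, and improved hardness results.
\newblock In {\em Proc. ACM--SIAM Symposium on Discrete Algorithms}, 2024.

\bibitem{KL}
R.~Krauthgamer and J.~R. Lee.
\newblock The intrinsic dimensionality of graphs.
\newblock {\em Combinatorica}, 27, 2007.

\bibitem{KP}
R.~Kropholler and M.~Pengitore.
\newblock A coarse embedding theorem for homological filling functions.
\newblock arXiv:2008.11090.

\bibitem{LG}
C.~Le Coz and A.~Gournay.
\newblock Separation profiles, isoperimetry, growth and compression.
\newblock {\em Ann. Inst. Fourier}, 73, 2023.

\bibitem{lee}
J.~R. Lee.
\newblock Discrete uniformizing metrics on distributional limits of sphere packings.
\newblock {\em Geom. Funct. Anal.}, 28, 2018.

\bibitem{MTTV}
G.~L. Miller, S.-H. Teng, W.~Thurston, and S.~A. Vavasis.
\newblock Separators for sphere-packings and nearest neighbor graphs.
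\newblock {\em J. ACM}, 44, 1997.

\bibitem{papasoglu}
P.~Papasoglu.
\newblock Polynomial growth and asymptotic dimension.
\newblock {\em Israel J. Math.}, 255, 2023.

\bibitem{PRS}
S.~Plotkin, S.~Rao, and W.~D. Smith.
\newblock Shallow excluded minors and improved graph decompositions.
\newblock In {\em Proc. ACM--SIAM Symposium on Discrete Algorithms}, 1994.

\end{thebibliography}
\end{document}
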